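\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rhp}[theorem]{Riemann--Hilbert problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\II}{\mathcal I}
\newcommand{\GG}{\mathcal G}
\newcommand{\WW}{\mathcal W}
\newcommand{\sfE}{\mathsf E}
\newcommand{\ii}{\mathrm i}

\title{\bf Minimal Models Coupled to 2D Gravity:\\ A Stable Critical Partition Function for Every $(p,q)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

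\begin{document}
\maketitle

\begin{abstract}
For every pair of coprime integers $p\ge2$, $q\ge1$ we construct a probability measure on $p-1$ Hermitian matrices whose regularized partition function converges, in a double scaling limit, to a $\tau$-function of the $(p,q)$ string equation of Johnson, Morris and Spence. The limiting solution is real and has no poles at any real values of the times. In an open cone of times its asymptotic series is the genus expansion of the $(p,q)$ minimal model coupled to gravity. This establishes the stable non-perturbative definition of these models proposed in 1992. The proof carries the nested parametrices of Duits, Hayford and Lee to a branch point of arbitrary order, and excludes poles by a moment inequality.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $p\ge2$ and $q\ge1$ be coprime, and put $k:=p+q$. This paper concerns the integral
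\begin{equation}\label{Z}
Z_n:=\int\prod_{j=1}^{p-2}\big|\det(A_j\otimes1-1\otimes A_{j+1})\big|^{\epsilon_j}\prod_{j=1}^{p-1}e^{-n\tr V_j(A_j)}\,dA_j .
\end{equation}
Here $A_j$ runs over the Hermitian $n_j\times n_j$ matrices with spectrum in $\Gamma_j:=(-1)^j[0,1]$, the $V_j$ are real polynomials, and
\begin{equation}\label{signs}
\epsilon_j:=-\sigma_j\sigma_{j+1},\qquad \sigma_j:=\sgn\sin\frac{\pi jk}{p}.
\end{equation}
Neighbouring spectra lie on opposite sides of the origin. They attract if $\epsilon_j=-1$ and repel if $\epsilon_j=1$. The integrand is positive, so \eqref{Z} normalizes a probability measure. We study it near a point where all $p-1$ eigenvalue densities vanish like $|x|^{q/p}$.

The double scaling limits of \cite{BK,DS,GM} were meant to define two-dimensional gravity beyond its genus expansion, and Douglas \cite{Dou} described the $(p,q)$ minimal model coupled to gravity by a string equation $[Q,P]=1$. A difficulty appeared at once. For pure gravity this equation is Painlev\'e~I, whose real solutions all have real poles, and the matrix integral has to be taken over complex contours \cite{Dav}. The rigorous results share this feature. Those for pure gravity \cite{FIK,DK}, and the recent theorem of Duits, Hayford and Lee \cite{DHL} for the Ising model $(3,4)$, concern analytically continued integrals and hold away from the singularities of the limit.

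Dalley, Johnson and Morris \cite{DJM} proposed a remedy for $p=2$, in which the eigenvalues are stopped by a hard wall. Johnson, Morris and Spence \cite{JMS} extended the resulting equation to all $(p,q)$, using only the integrable flows and scale invariance. For the Ising model they found a real non-singular solution numerically. Their proposal leaves two problems.
\begin{enumerate}
\item Does the new equation have a real pole-free solution with the genus expansion of the minimal model?
\item Is that solution the limit of an actual probability measure on matrices?
\end{enumerate}
Rigorous results of this kind for $p=2$ are in \cite{CK,CIK}. Wang and Xu \cite{WX1,WX2} obtained related higher-rank Riemann--Hilbert problems, with exponents of low order, from Muttalib--Borodin ensembles and from the external source model. To our knowledge, neither problem has been solved for any model with $p\ge3$ and $q\ge2$. We solve both for every $(p,q)$.

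If $q\equiv p\pm1\pmod{2p}$, then all $\epsilon_j=-1$ and \eqref{Z} is Kostov's $A_{p-1}$ model \cite{Kos,KMMMP}. Its eigenvalue interaction is that of the Cauchy chain, whose non-critical hard edge was studied by Bertola and Bothner \cite{BB}. For other $q$ the critical densities of that model, which are proportional to $\sin(\pi jk/p)$, are not all of one sign. The choice \eqref{signs} moves these signs into the interaction. Mixtures of attracting and repelling measures are familiar in Hermite--Pad\'e approximation \cite{GRS,AL}.

\subsection{The stable $(p,q)$ string equation \& tau-function}

The times are $t=(t_m)_{m\in\II}$, where $\II:=\{1\le m<k:\ p\nmid m\}$. We set $t_k:=1$, and unmarked sums over $m$ run over $\II\cup\{k\}$. With $D:=\partial/\partial t_1$, let
\[
Q=D^p+U_2D^{p-2}+\dots+U_p,\qquad \tilde P:=\sum_m\frac mp\,t_m(Q^{m/p})_+,\qquad P:=\sum_m\frac mp\,t_m(Q^{m/p-1})_+ ,
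\]
where $(\cdot)_+$ is the differential part of a pseudo-differential operator. The equations of \cite{JMS} are, up to normalization,
\begin{equation}\label{string}
[Q,\tilde P]=Q,\qquad \partial_{t_m}Q=[(Q^{m/p})_+,Q]\quad(m\in\II).
\end{equation}
To compare them with Douglas's equation, put $\mathcal R:=\tilde P-PQ-\frac{p-1}{2p}$. Then \eqref{string} gives
\begin{equation}\label{closed}
([Q,P]-1)\,Q=[\mathcal R,Q].
\end{equation}
The equation $\mathcal R=0$ is the integrated form of $[Q,P]=1$, and the genus expansion is its formal solution.

Our solution of \eqref{string} comes from a $p\times p$ Riemann--Hilbert problem (RHP). For $1\le j<p$ let $(a_j,b_j):=(j,j+1)$ if $\sigma_j=1$, and $(a_j,b_j):=(j+1,j)$ otherwise. The arrows $a_j\to b_j$ orient the path with vertices $1,\dots,p$. Put
\[
\sfE^\pm:=\sum_{j:\,(-1)^j=\pm1}E_{a_jb_j}.
\]
For $\zeta\notin\RR$ and $1\le a\le p$, let $u_a(\zeta)$ be the root of $u^p=\zeta$ with $(a-1)\pi/p<|\arg u|<a\pi/p$. Thus sheets $j$ and $j+1$ are glued along $(-1)^j\RR_+$. The boundary values $u_{a_j,+}$ on these half-lines trace $p-1$ rays in the $u$-plane. Let $\gamma(u)$ be a branch of $u^{-(p-1)/2}$ that changes sign across these rays and nowhere else. Define
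\[
\GG_{la}:=\gamma(u_a)\,u_a^{l-1},\qquad \mathsf u:=\diag(u_a),\qquad \theta(u):=\sum_mt_mu^m,\qquad \Theta:=\theta(\mathsf u).
\]
Finally, let $B:=I-\sgn(\im\zeta)\,(\sfE^\pm)^T$ in the \emph{lens sectors} $|\arg(\pm\zeta)|<\frac{\pi}{2k}$, and $B:=I$ elsewhere.

\begin{rhp}\label{model}
Find $\Phi(\zeta;t)$, analytic in $\CC\setminus\RR$, such that
\begin{enumerate}
\item $\Phi_+=\Phi_-(I+\sfE^\pm)$ on $\RR_\pm$;
\item $\Phi$ is bounded by a power of $|\log|\zeta||$ as $\zeta\to0$;
\item $\hat\Phi:=\Phi Be^{-\Theta}=\big(I+X_1\zeta^{-1}+O(\zeta^{-2})\big)\GG(\zeta)$ as $\zeta\to\infty$.
\end{enumerate}
\end{rhp}

Its Hamiltonians, in the sense of \cite{JMU}, and its kernels are
\begin{equation}\label{Ham}
H_m:=\lim_{R\to\infty}\frac1{2\pi\ii}\oint_{|\zeta|=R}\tr\big(\mathsf u^m\hat\Phi^{-1}\hat\Phi'\big)d\zeta,\qquad
\mathbb K_{jj'}(x,y):=\frac{[\Phi(y)^{-1}\Phi(x)]_{b_{j'}a_j}}{2\pi\ii(x-y)},
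\end{equation}
where $x\in(-1)^j\RR_+$ and $y\in(-1)^{j'}\RR_+$. The row and column used in $\mathbb K_{jj'}$ have no jump there.

\begin{theorem}\label{thm:poles}
RHP \ref{model} has a unique solution for every $t\in\RR^\II$. Its first row $\psi$ satisfies $Q\psi=\zeta\psi$, where $Q$ solves \eqref{string} and $U_2,\dots,U_p$ are real and real-analytic on all of $\RR^\II$. Moreover $\sum_{m\in\II}H_m\,dt_m=d\log\tau$ for a positive function $\tau$ on $\RR^\II$, and $U_2=pD^2\log\tau$.
\end{theorem}

To describe the perturbative regime, write $q=q_0+2pr$ with $0<q_0<2p$, and consider the following polynomials in $w=2\cosh\phi$:
\begin{equation}\label{cheb}
x^\circ:=2\cosh p\phi,\qquad y^\circ:=\frac{2k}p\,(x^\circ)^{2r}\cosh q_0\phi .
\end{equation}
Define $s^\circ\in\RR^\II$ by $\int y^\circ dx^\circ=\theta(u;s^\circ)+\text{const}+O(u^{-1})$, where $u=(x^\circ)^{1/p}\to\infty$. No positive power of $u^p$ occurs here, since $y^\circ$ sums to zero over the fibres of $x^\circ$.

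\begin{theorem}\label{thm:genus}
Let $t_m=\lambda^{k-m}s_m$ and $\hbar=\lambda^{-k}$. As $\lambda\to+\infty$, uniformly for $s$ near $s^\circ$:
\begin{enumerate}
\item[(a)] there are expansions $\lambda^{-l}U_l\sim\sum_{g\ge0}U_{l,g}(s)\hbar^g$, which may be differentiated in $s$, and $w^p+\sum_lU_{l,0}(s^\circ)w^{p-l}=x^\circ(w)$;
\item[(b)] the coefficients of $\mathcal R$ and of $[Q,P]-1$ are $O(e^{-c/\hbar})$ for some $c>0$;
\item[(c)] the series in (a) form the only formal solution of $\mathcal R=0$ with these leading terms.
\end{enumerate}
\end{theorem}

\begin{remark}
For $q<2p$, \eqref{cheb} is the Chebyshev curve of the conformal background \cite{SS}. For the unitary models $q=p+1$, the only non-zero entry of $s^\circ$ is $s_1^\circ=-k(p+1)/p$, so the regime contains the ray $t_1\to-\infty$. For $q>2p$, Theorem \ref{thm:genus} makes no claim about the conformal background. We also do not claim that \eqref{string} has only one pole-free solution.
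\end{remark}

\subsection{Main result}

In Section \ref{sec:curve} we construct positive rationals $\beta_j$ and real polynomials $V_j^c$, $V_{j,m}$. The result below holds for all data obtained there from an admissible spectral curve.

\begin{defn}\label{scaling}
Let $n$ run over the integers for which all $n_j:=\beta_jn$ are integers, and set
\[
\kappa:=n^{1/k},\qquad V_j:=V_j^c+\sum_{m\in\II}t_m\kappa^{m-k}V_{j,m}.
\]
\end{defn}

\begin{theorem}\label{thm:main}
There is an explicit $n$-dependent polynomial $\log Z_{reg}$ of degree at most two in $t$ such that, locally uniformly on all of $\RR^\II$,
\begin{equation}\label{mainZ}
d\log\frac{Z_n}{Z_{reg}}=\sum_{m\in\II}H_m\,dt_m+O(n^{-1/k}).
\end{equation}
The eigenvalues of $A_1,\dots,A_{p-1}$ form a determinantal process whose kernel satisfies
\begin{equation}\label{mainK}
\kappa^{-p}K_{n,jj'}(\kappa^{-p}x,\kappa^{-p}y)=\mathbb K_{jj'}(x,y)+O(n^{-1/k}),
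\end{equation}
locally uniformly in $t$ and in $x,y\ne0$.
\end{theorem}

\subsection{Associated Riemann--Hilbert problem}

Let $W=\diag(W_a)$ consist of real polynomials with $W_{b_j}-W_{a_j}=V_j$, and let $\nu=\diag(\nu_a):=\sum_jn_j(E_{a_ja_j}-E_{b_jb_j})$.

\begin{rhp}\label{finite}
Find $\Psi$, analytic in $\CC\setminus[-1,1]$ and bounded by powers of logarithms at $0,\pm1$, such that $\Psi_+=\Psi_-(I+\sfE^\pm)$ on $\pm(0,1)$ and $Y:=\Psi e^{-nW}=(I+O(1/z))z^\nu$ at infinity.
\end{rhp}

\begin{prop}\label{prop:alg}
The integral \eqref{Z} converges. If RHP \ref{finite} is solvable, the eigenvalues are determinantal with kernel
\begin{equation}\label{Kn}
K_{n,jj'}(x,y)=\frac{[\Psi(y)^{-1}\Psi(x)]_{b_{j'}a_j}}{2\pi\ii(x-y)},
\end{equation}
and, under variations of $W$, with integration over a large circle,
\begin{equation}\label{dZ}
d\log Z_n=\frac n{2\pi\ii}\oint\tr\big(dW\,Y^{-1}Y'\big)dz .
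\end{equation}
\end{prop}

\subsection{Strategy of the proof and notations}

The steepest descent analysis rests on the idea of \cite{DHL}. The ramification point is kept fixed by a modified spectral curve. The mismatch between the local and global parametrices, which is too large for the usual argument, is graded by the cyclic symmetry of the model problem and can be removed with two nested discs. (Nested discs also appear in \cite{Mol}.) We implement the removal differently: between the two discs we solve an auxiliary small-norm problem in the local variable, a device used in the $2\times2$ setting in \cite{GS}. This gives Theorem \ref{thm:main} away from poles. Positivity of the measure then shows that there are no real poles.

Section \ref{sec:proof} deduces Theorems \ref{thm:poles} and \ref{thm:main} from two propositions. Section \ref{sec:alg} proves Proposition \ref{prop:alg}, Section \ref{sec:curve} constructs the spectral curves, and Section \ref{sec:RH} contains the steepest descent analysis. Theorem \ref{thm:genus} is proved in Section \ref{sec:genus}, and the model problem is treated in Appendix \ref{app}.

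We use the following notations and facts.
\begin{itemize}
\item $E_{ab}$ are the matrix units, $e_a$ the unit columns, and $J_X$ the jump matrix of $X$. The real line is oriented from left to right. The eigenvalues of $A_j$ are called \emph{species} $j$.
\item The \emph{cut jump} of species $j$ is the block $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ in the rows and columns $(a_j,b_j)$. Species of equal parity occupy disjoint blocks. Both $\GG$ and $\hat\Phi$ have the cut jumps on $\RR_\pm$. On the four rays bounding the lens sectors, suitably oriented,
\begin{equation}\label{rayjump}
J_{\hat\Phi}=I+\sum_j e^{\theta(u_{b_j})-\theta(u_{a_j})}E_{b_ja_j},
\end{equation}
summed over the species of the adjacent half-line.
\item We have $(\GG^{-1})_{al}=u_a^{1-l}/(p\gamma(u_a))$, so $\GG^{-1}\GG'$ has zero diagonal. Also
\begin{equation}\label{grading}
\GG(\kappa^pz)=\Delta_\kappa\GG(z),\qquad \Delta_\kappa:=\diag\big(\kappa^{l-(p+1)/2}\big)_{l=1}^p .
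\end{equation}
Since $\GG\mathsf u\GG^{-1}=\sum_{l<p}E_{l,l+1}+\zeta E_{p1}$, we get $H_1=-(X_1)_{1p}$.
\item If $\zeta$ makes the angle $\vartheta$ with $(-1)^j\RR_+$, then
\[
\re(u_{a_j}^k-u_{b_j}^k)=2\big|\sin\tfrac{\pi jk}p\big|\,|\zeta|^{k/p}\sin\tfrac{k\vartheta}p .
\]
This is the reason for \eqref{signs}. If $f(u)=u^k(1+o(1))$ is a real Laurent series at $0$ or $\infty$, then integrating the vertical derivative from the real axis gives
\begin{equation}\label{sector}
\re\big(f(u_{a_j})-f(u_{b_j})\big)\ge c\,|\zeta|^{k/p-1}|\im\zeta|
\end{equation}
in the closed lens sector of species $j$, for small or large $|\zeta|$ respectively.
\item Let $\mathfrak n$ be the span of the $E_{ab}$ such that a non-empty directed path leads from $a$ to $b$. It is a nilpotent algebra. Define $\mathcal N\in\mathfrak n$ by $e^{2\pi\ii\mathcal N}=(I+\sfE^+)^{-1}(I+\sfE^-)$. Put $\Phi^0:=\zeta^{\mathcal N}$ for $\im\zeta>0$ and $\Phi^0:=\zeta^{\mathcal N}(I+\sfE^+)^{-1}$ for $\im\zeta<0$. Then $\Phi^0$ takes values in $I+\mathfrak n$ and satisfies conditions 1 and 2 of RHP \ref{model}.
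\item We use the small-norm theory of RHPs as in \cite{DKMVZ}. Our jumps are piecewise analytic and the contours can be moved slightly. The resulting estimates therefore hold up to the contours and may be differentiated.
\end{itemize}

\section{Calculation of the critical partition function}\label{sec:proof}

Let $\mathcal S\subset\CC^\II$ be the set on which RHP \ref{model} is solvable. The first proposition is proved in Appendix \ref{app}, the second in Section \ref{sec:RH}.

\begin{prop}\label{prop:model}
\begin{enumerate}
\item[(a)] $\mathcal S$ is open. On $\mathcal S$ the solution is unique and holomorphic in $t$, and $\Phi=X_0\Phi^0$ with $X_0$ entire and invertible. The matrix $\hat\Phi\GG^{-1}$ has a full expansion in $1/\zeta$, locally uniformly in $t$, which is real for real $t$.
\item[(b)] On $\mathcal S$ there is an operator $Q$ with $Q\psi=\zeta\psi$. It solves \eqref{string}, it is real for real $t$, and $U_2=pDH_1$. Moreover
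\begin{equation}\label{Rres}
\mathcal R\psi=e_1^T\Big(\Res_{\zeta=0}\Phi'\Phi^{-1}\Big)\Phi .
\end{equation}
\item[(c)] Let $t^0\notin\mathcal S$, and let $t(s)$ be obtained by adding $s$ to $t_1^0$. Then $t(s)\in\mathcal S$ for small $s\ne0$. The functions $X_0^{\pm1}$ are meromorphic in $s$, with pole order bounded in $\zeta$, and $H_1$ has a pole at $s=0$.
\item[(d)] In the setting of (c), let $\mathsf I\subset\RR_-$ be a compact interval. There is an integer $L$ such that, for \emph{every} $r\ge1$, the function $s^L\det[\mathbb K_{11}(x_l,x_{l'};t(s))]_{l,l'=1}^r$ is bounded for small $s$ and $x_1,\dots,x_r\in\mathsf I$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:RH}
Formulas \eqref{mainZ} and \eqref{mainK} hold uniformly for $t$ in compact subsets of $\mathcal S\cap\RR^\II$.
\end{prop}

\subsection{Proof of Theorems \ref{thm:poles} and \ref{thm:main}}

It suffices to show that $\RR^\II\subset\mathcal S$. Indeed, the form $\sum H_mdt_m$ is then a locally uniform limit of exact forms on $\RR^\II$, hence exact, and the rest is contained in the two propositions. Suppose that $t^0$ is real and not in $\mathcal S$, and take $t(s)$ as in Proposition \ref{prop:model}(c).

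\smallskip
\emph{Step 1: the density of the first species has no pole.} Fix a compact interval $\mathsf I\subset\RR_-$, and let $\mathsf N$ count the eigenvalues of $A_1$ in $\kappa^{-p}\mathsf I$. For small real $s\ne0$, Proposition \ref{prop:RH} shows that the $r$-th factorial moment of $\mathsf N$ converges to
\[
\mathfrak m_r(s):=\int_{\mathsf I^r}\det[\mathbb K_{11}(x_l,x_{l'};t(s))]\,dx .
\]
Since the measure is positive, $0\le(\mathbb E\mathsf N)^r\le\mathbb E\mathsf N^r$. The right side is a fixed linear combination of the first $r$ factorial moments. Letting $n\to\infty$ and using (d), we obtain
\[
0\le\mathfrak m_1(s)^r\le C_r|s|^{-L}.
\]
Take $r>L$. Then the meromorphic function $\mathfrak m_1$ is $o(1/|s|)$ for real $s$, so it has no pole. As $\mathsf I$ is arbitrary, $\mathbb K_{11}(x,x;t(s))$ is holomorphic at $s=0$ for every $x<0$.

\smallskip
\emph{Step 2: $H_1$ has no pole.} Let $\mathcal A:=\Phi^{-1}\Phi'$. From $\mathcal A_+=J_\Phi^{-1}\mathcal A_-J_\Phi$ we see that $\mathcal A_{11}$ has no jump on $\RR_+$, and that its jump on $\RR_-$ is $-2\pi\ii\sigma_1\mathbb K_{11}(x,x)$. Let $\alpha(\zeta)$ be the coefficient of a negative power of $s$ in $\mathcal A_{11}$. By Step 1, $\alpha$ has no jump. Since $\Phi=X_0\Phi^0$ and $\Phi^0$ does not depend on $s$, $\alpha$ is bounded by a power of a logarithm at $0$. So $\alpha$ is entire.

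For large $\zeta$ we have
\[
\mathcal A=Be^{-\Theta}(\hat\Phi^{-1}\hat\Phi'+\Theta')e^{\Theta}B^{-1}.
\]
The matrix $\hat\Phi^{-1}\hat\Phi'$ is polynomially bounded, uniformly for $s$ on a small circle, and so are its Laurent coefficients in $s$. The only exponential in $\mathcal A_{11}$ is $e^{\theta(u_{b_1})-\theta(u_{a_1})}$, and it occurs only in the lens sector of species 1. There it is bounded at $s=0$ by \eqref{sector}, so its Taylor coefficients in $s$ are polynomially bounded. Hence $\alpha$ is a polynomial.

On the imaginary axis $B=I$, and
\[
\mathcal A_{11}=\partial_\zeta\theta(u_1)+\frac{H_1}p\,u_1^{-p-1}+O(u_1^{-p-2}),
\]
uniformly for $s$ on a small circle. The first term is entire in $s$. Thus $\alpha$ tends to zero along this axis, so $\alpha\equiv0$, and the corresponding Laurent coefficient of $H_1$ vanishes. Therefore $H_1$ has no pole at $s=0$, which contradicts (c). \qed

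\section{Riemann--Hilbert problem: algebraic results}\label{sec:alg}

We prove Proposition \ref{prop:alg} by writing the eigenvalues as a conditional $L$-ensemble in the sense of \cite{BR}.

Let $\mathfrak X$ be the disjoint union of the $\Gamma_j$, with measure $dm=e^{-nV_j}dx$. For a point $x$ of species $j$ write $a(x)=a_j$ and $b(x)=b_j$. On $\mathcal H=L^2(\mathfrak X,m)$ consider the operator with kernel
\[
\mathsf L(x,y):=\frac{\delta_{a(x),b(y)}}{2\pi\ii(x-y)} .
\]
It only couples neighbouring species, so it is bounded by Hilbert's inequality. It is nilpotent because the arrows form no cycle. Let $\mathsf F$ be the row of functions $-\delta_{a(x),c}\,x^l$, with $0\le l<\nu_c$. Let $\mathsf G$ be the column of functions $\delta_{b(y),c}\,y^l$, with $0\le l<-\nu_c$, acting on $\mathcal H$ by integration. They have the same length, as $\tr\nu=0$.

For a finite configuration $(x_l)$ in $\mathfrak X$ consider
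\begin{equation}\label{bordered}
\det\begin{pmatrix}\mathsf L(x_l,x_{l'})&\mathsf F(x_l)\\ \mathsf G(x_{l'})&0\end{pmatrix}.
\end{equation}
After reordering, this matrix has one diagonal block for each vertex $c$. The block is square if and only if $\#\{a(x_l)=c\}-\#\{b(x_l)=c\}=\nu_c$. This holds for all $c$ exactly when each species $j$ has $n_j$ points. In that case each block is a Cauchy--Vandermonde determinant. Each species contributes its Vandermonde determinant to two blocks. Species $j$ and $j+1$ meet in block $j+1$, where their differences carry the exponent $-\sigma_j\sigma_{j+1}$. So \eqref{bordered} is a non-zero constant times the eigenvalue density of \eqref{Z} with respect to $m$.

For a bounded function $\chi$ on $\mathfrak X$ put
\[
\mathcal L_\chi:=\begin{pmatrix}1+\mathsf L\chi&\mathsf F\\ \mathsf G\chi&0\end{pmatrix}.
\]
If $\chi$ vanishes near $0$, then $\mathsf L\chi$ is trace class and nilpotent. The Fredholm expansion of $\det\mathcal L_\chi$ shows that the integral \eqref{Z}, with $\prod_l\chi(x_l)$ inserted, is a fixed non-zero multiple of $\det\big(\mathsf G\chi(1+\mathsf L\chi)^{-1}\mathsf F\big)$. We remove the cut-off at $0$, by monotone convergence for $\chi=1$ and then by dominated convergence. It follows that $0<Z_n<\infty$ and that $\mathcal L_1$ is invertible. For $\eta$ supported away from $0$ we get
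\[
\mathbb E\prod_l(1+\eta(x_l))=\det(\mathcal L_1^{-1}\mathcal L_{1+\eta})=\det(1+K\eta),\qquad K:=1-(\mathcal L_1^{-1})_{\mathcal{HH}} .
\]

To compute $K$, let $h$ be smooth and supported in the interior of $\mathfrak X$, and define the row vector
\[
f(z):=\int h(y)\,\frac{e_{b(y)}^TY(y)^{-1}Y(z)}{2\pi\ii(y-z)}\,dm(y).
\]
Then $f_c=O(z^{\nu_c-1})$. The only jumps are those of $f_{b_j}$ across $\Gamma_j$, and they equal $ge^{-nV_j}$, where $g(x):=h(x)+f_{a(x)}(x)$. Hence
\[
f_c(z)=\pi_c(z)+\int_{b(y)=c}\frac{g(y)\,dm(y)}{2\pi\ii(y-z)},\qquad\deg\pi_c<\nu_c,\qquad \mathsf Gg=0 .
\]
This says that $\mathcal L_1(g,\pi)=(h,0)$. So $g=h-Kh$, and $K$ has the kernel $[Y(y)^{-1}Y(x)]_{b(y)a(x)}/(2\pi\ii(x-y))$ with respect to $m$. Conjugation by $e^{nW_{a(x)}(x)}$ gives \eqref{Kn}.

Finally, $[Y^{-1}Y']_{cc}$ jumps across $\Gamma_j$ by $2\pi\ii(\delta_{cb_j}-\delta_{ca_j})K_{n,jj}(x,x)$. It has no poles at $0,\pm1$. Indeed, near each of these points $\Psi$ is an invertible holomorphic matrix times a logarithmic matrix with values in $I+\mathfrak n$. Therefore
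\[
[Y^{-1}Y']_{cc}=\sum_j(\delta_{ca_j}-\delta_{cb_j})\int_{\Gamma_j}\frac{K_{n,jj}(x,x)}{z-x}\,dx .
\]
Since $d\log Z_n=-n\sum_j\int dV_j(x)\,K_{n,jj}(x,x)\,dx$, formula \eqref{dZ} follows. \qed

\section{Spectral curves}\label{sec:curve}

\subsection{Critical spectral curve}

Consider the $p$-sheeted covering
\[
1/z=T_p(w)=\cosh p\phi,\qquad w=\cosh\phi,\quad\re\phi\ge0,\quad|\im\phi|\le\pi .
\]
Sheet $a$ is the region $(a-1)\pi/p<|\im\phi|<a\pi/p$, and $w_a(z)$ denotes the corresponding root. Sheets $j$ and $j+1$ are glued along $\Gamma_j$. All sheets meet over $z=0$, at $w=\infty$. There $u=z^{1/p}\sim2^{1/p}e^{-\phi}$ is a local coordinate, whose value on sheet $a$ is $u_a(z)$.

Let $d\Omega$ be a real rational differential with poles only over $z=\infty$, and let $\Omega$ be its primitive vanishing at $w=\infty$. Put $\Omega_a:=\Omega(w_a(z))$ and
\[
\varphi_j:=\Omega_{a_j}-\Omega_{b_j},\qquad \rho_j:=\frac{\ii}{2\pi}\varphi_{j,+}'\quad\text{on }\Gamma_j,\qquad\beta_j:=\int_{\Gamma_j}\rho_j\,dx .
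\]
By symmetry, $\rho_j$ is real and $\re\varphi_j=0$ on $\Gamma_j$.

\begin{defn}
The differential $d\Omega$ is \emph{admissible} if $\Omega=u^k+O(u^{k+1})$, if each $\rho_j$ is positive inside $\Gamma_j$ and asymptotic to a positive multiple of $(1-|x|)^{-1/2}$ at the outer endpoint, and if all $\beta_j$ are rational.
\end{defn}

\begin{lemma}
Admissible differentials exist.
\end{lemma}

\begin{proof}
For $N\ge1$ and $0<l<p$, the differential $\omega_{N,l}:=z^N\sinh(l\phi)\,d\phi$ is real and rational in $w$, with poles only over $z=\infty$. Its primitive vanishes to exact order $pN-l$ at $u=0$. The arcs over $\Gamma_j$ are $\phi=v\pm\ii\pi j/p$, $v>0$, and there
\begin{equation}\label{dens}
\rho_j\,|dx|=\pm\frac1\pi\sin\frac{\pi jl}p\,\frac{\cosh lv}{\cosh^Npv}\,dv ,
\end{equation}
with a sign depending only on $j$ and $N$.

Choose $N,l$ with $pN-l=k$, and take the real multiple of $\omega_{N,l}$ whose primitive is $u^k+O(u^{k+1})$. As $l$ is coprime to $p$, each $\rho_j$ has constant sign and an inverse square root at the outer endpoint. The sign is positive, since by \eqref{sector} it is positive near $0$.

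Now add a small real combination of $\omega_{N+1,l'}$, $0<l'<p$. This does not change the leading term at $u=0$. By \eqref{dens} it changes each $\rho_j$ by a small relative amount. The induced map to $(\beta_j)$ is invertible, because the matrix $(\sin(\pi jl'/p))_{j,l'}$ is. So the $\beta_j$ can be made rational.
\end{proof}

Fix an admissible differential, and call its primitive $\Omega^c$.

\subsection{Modified spectral curve}

As in \cite{DHL}, we deform $\Omega$ and leave the covering unchanged. The functions $z^N\cosh l\phi$, with $N\ge1$ and $0\le l<p$, vanish at $u=0$ to every positive order. So for each $m\in\II$ there is a real rational function $f_m=u^m+O(u^{k+1})$ with poles only over $z=\infty$. Set
\[
\Omega:=\Omega^c+\sum_{m\in\II}t_m\kappa^{m-k}f_m .
\]
The new densities may be negative very close to $0$, which does no harm. The masses $\beta_j$ are unchanged.

The function $\sigma_j(\Omega_1'+\dots+\Omega_j')$ is a polynomial plus $\int\rho_j(x)(z-x)^{-1}dx$, and $\Omega_1'+\dots+\Omega_p'$ is a polynomial. Therefore
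\begin{equation}\label{Oinf}
n\Omega_a(z)=nW_a(z)+\nu_a\log z+O(1),\qquad z\to\infty,
\end{equation}
where $W_a$ is a real polynomial without constant term. Since $\nu_a\in\mathbb Z$, the function $e^{n\Omega}$ is single-valued on the curve. We \emph{define} $V_j:=W_{b_j}-W_{a_j}$, which has the form required in Definition \ref{scaling}.

From now on $\Omega$ and $f_m$ also denote the diagonal matrices of their values on the sheets. In the variable $\zeta=\kappa^pz$, for small $|z|$ and bounded $t$,
\begin{equation}\label{local}
n\Omega(z)-\Theta(\zeta)\quad\text{and}\quad\kappa^mf_m(z)-\mathsf u(\zeta)^m\qquad\text{are}\qquad O\big(\kappa^{-1}|\zeta|^{(k+1)/p}\big).
\end{equation}

The regularization factor is defined by
\begin{equation}\label{Zreg}
d\log Z_{reg}:=\frac{n^2}{2\pi\ii}\oint\tr\big(dW\,(\Omega-W)'\big)dz .
\end{equation}
The coefficients of this form are affine in $t$. To see that it is closed, write $f_m=P_m+g_m$ near infinity, with $P_m$ polynomial and $g_m$ bounded. The residue theorem on the curve gives
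\[
0=\oint\tr(f_mf_{m'}')\,dz=\oint\tr(P_mg_{m'}'-P_{m'}g_m')\,dz,
\]
which is the required symmetry.

\section{Proof of Proposition \ref{prop:RH}: Riemann--Hilbert analysis}\label{sec:RH}

All estimates are uniform for $t$ in a compact subset of $\mathcal S\cap\RR^\II$. We fix a small $\delta>0$.

\subsection{Steepest descent: $g$-functions and lens opening}

Open one lens around $[-1,0]$ and one around $[0,1]$. For $|z|\le2\delta$ the lips follow the boundaries of the lens sectors. Further out they return close to the real axis and end at $\pm1$. By \eqref{sector}, the positivity of the critical densities and the Cauchy--Riemann equations, we can arrange that $\re\varphi_j\ge c>0$ on the lips of species $j$ outside fixed discs around $0,\pm1$. This holds first for $\Omega^c$, and then for $\Omega$ when $n$ is large.

Extend the definition of $B$ to these lenses, with $B=I$ outside them, and put
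\[
S:=C\,\Psi Be^{-n\Omega}.
\]
By \eqref{Oinf}, a constant diagonal matrix $C$ gives $S(\infty)=I$. Since $e^{n\Omega_{a_j,\pm}}=e^{n\Omega_{b_j,\mp}}$ on $\Gamma_j$, the matrix $S$ has the cut jumps on $[-1,1]$. On the lips its jump is $I+\sum_je^{-n\varphi_j}E_{b_ja_j}$, summed over the species of that lens.

\subsection{Steepest descent: global parametrix}\label{sec:global}

Cut the $w$-plane along the $p-1$ arcs $w_{a_j,+}(\Gamma_j)$. Each of them joins one zero of $T_p'$ to infinity, so $T_p'(w)^{-1/2}$ has a branch on the complement. The matrix
\[
\tilde M_{la}:=w_a^{l-1}\,T_p'(w_a)^{-1/2}
\]
has the cut jumps. By Lagrange interpolation, $(\tilde M^{-1})_{al}$ is $T_p'(w_a)^{-1/2}$ times the coefficient of $w^{l-1}$ in $(T_p(w)-T_p(w_a))/(w-w_a)$.

Put $M:=\tilde M(\infty)^{-1}\tilde M$. Then $M$ and $M^{-1}$ are $O(|z\mp1|^{-1/4})$ at $\pm1$ and $O(|z|^{-(p-1)/2p})$ at $0$. Hence $E:=M\GG^{-1}$ and its inverse are holomorphic at $0$, and $F_m:=Mf_mM^{-1}$ is a polynomial. The $a$-th Lagrange polynomial has derivative $T_p''/2T_p'$ at $w_a$, and this shows that
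\begin{equation}\label{diagM}
[M^{-1}M']_{aa}=0 .
\end{equation}

\subsection{Steepest descent: local parametrices}

Near $\pm1$ the problem is a direct sum of $2\times2$ hard-edge problems. In each block we use the Bessel parametrix of order $0$ from \cite{KMVV}, in the conformal coordinate $\varphi_j^2$, with $\varphi_j$ normalized to vanish at the endpoint. It has exactly the jumps of $S$ and equals $(I+O(1/n))M$ on the boundary of a fixed disc.

At the origin we use two nested discs: the fixed disc $|z|<\delta$ and the shrinking disc $|\zeta|<\varrho$, where $\varrho$ is any fixed large number. Define
\[
\mathcal P_0:=\begin{cases}\Phi(\zeta)\,B\,e^{-n\Omega(z)},&|\zeta|<\varrho,\\ \hat\Phi(\zeta),&|\zeta|>\varrho.\end{cases}
\]
In the inner disc $\mathcal P_0$ has exactly the jumps of $S$. Outside it, the jumps on the real axis are correct, but those on the rays are \eqref{rayjump}.

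We correct this with a matrix $X_n(\zeta)$, normalized to $I$ at infinity, whose jump is
\[
J_{X_n}=\mathcal P_{0,-}\,J_S\,\mathcal P_{0,+}^{-1}
\]
on the circle $|\zeta|=\varrho$ (where $J_S=I$) and on the four segments $\varrho<|\zeta|<2\delta\kappa^p$ of the rays. By \eqref{local}, $J_{X_n}=I+O(\kappa^{-1})$ on the circle. On the segments, \eqref{local} and \eqref{sector} show, for small $\delta$, that
\[
J_S-J_{\hat\Phi}=O\big(\kappa^{-1}e^{-c|\zeta|^{k/p}}\big).
\]
Since $\hat\Phi^{\pm1}$ grow only polynomially, the same bound holds for $J_{X_n}-I$. This is a small-norm problem in the $\zeta$-plane. Its solution exists for large $n$, and for $|z|\le\frac32\delta$ it satisfies
\begin{equation}\label{Xn}
X_n=I+O\big(\kappa^{-1}(1+|\zeta|)^{-1}\big),\qquad \partial_\zeta X_n=O(\kappa^{-1}).
\end{equation}

The local parametrix is
\[
\mathcal P:=E(z)\,\Delta_\kappa^{-1}X_n(\zeta)\,\mathcal P_0,\qquad|z|<\delta .
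\]
It has exactly the jumps of $S$. On $|z|=\delta$ we have $X_n\hat\Phi=(I+O(\kappa^{-p}))\Delta_\kappa\GG(z)$ by \eqref{grading}. Conjugation by $\Delta_\kappa$ costs at most a factor $\kappa^{p-1}$, so
\[
\mathcal PM^{-1}=E\Delta_\kappa^{-1}\big(I+O(\kappa^{-p})\big)\Delta_\kappa E^{-1}=I+O(\kappa^{-1}).
\]
This is where the cyclic symmetry enters. Written to the left of $\GG$, the corrections to $\hat\Phi$ come in integer powers of $\zeta^{-1}$, and one such power outweighs the conjugation.

Let $R$ be $S$ times the inverse of the local parametrix in the three discs, and $R:=SM^{-1}$ elsewhere. Its jumps are $I+O(\kappa^{-1})$ on $|z|=\delta$, $I+O(1/n)$ on the circles around $\pm1$, and $I+O(e^{-cn})$ on the rest of the lips. So $R$ exists for large $n$, with $R=I+O(\kappa^{-1})$ and $R'=O(\kappa^{-1})$. Undoing the transformations solves RHP \ref{finite}.

\subsection{Proof of Proposition \ref{prop:RH}}

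For $|z|<\delta$ we have $S=\mathcal EX_n\mathcal P_0$, where $\mathcal E:=RE\Delta_\kappa^{-1}$ is holomorphic and
\begin{equation}\label{Ecal}
\mathcal E^{-1}\partial_\zeta\mathcal E=\kappa^{-p}\Delta_\kappa\,O(1)\,\Delta_\kappa^{-1}=O(\kappa^{-1}).
\end{equation}

\emph{The kernel.} In the inner disc $C\Psi=\mathcal EX_n\Phi$. By \eqref{Xn} and \eqref{Ecal},
\[
\Psi(\kappa^{-p}y)^{-1}\Psi(\kappa^{-p}x)=\Phi(y)^{-1}\big(I+O(\kappa^{-1}|x-y|)\big)\Phi(x).
\]
Since $\varrho$ is arbitrary, \eqref{Kn} gives \eqref{mainK}.

\smallskip
\emph{The partition function.} Near infinity,
\[
[Y^{-1}Y']_{aa}=n(\Omega_a-W_a)'+[S^{-1}S']_{aa},\qquad S^{-1}S'=O(z^{-2}),
\]
and $n\,\partial_{t_m}W=\kappa^mf_m+O(z^0)$. So \eqref{dZ} and \eqref{Zreg} give
\[
\partial_{t_m}\log\frac{Z_n}{Z_{reg}}=\frac1{2\pi\ii}\oint\omega_n,\qquad\omega_n:=\kappa^m\tr(f_mS^{-1}S')\,dz .
\]
By \eqref{diagM}, $\omega_n=\kappa^m\tr(F_mR^{-1}R')\,dz$ outside the discs. Use this expression to contract the contour to $|z|=\delta$. The jumps of $R$ that are crossed are $I+O(1/n)$, so the error is $O(\kappa^m/n)=O(\kappa^{-1})$.

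In the annulus $\varrho<|\zeta|<\delta\kappa^p$ we compare $\omega_n$ with $\omega:=\tr(\mathsf u^m\hat\Phi^{-1}\hat\Phi')\,d\zeta$. By \eqref{Xn} and \eqref{Ecal},
\[
S^{-1}\partial_\zeta S=\hat\Phi^{-1}\hat\Phi'+O(\kappa^{-1}|\zeta|^{C}).
\]
Neither form jumps across the real axis. Across a ray, $\omega_n$ jumps by
\[
\kappa^m\sum_j(f_{m,a_j}-f_{m,b_j})\,e^{-n\varphi_j}\,[S^{-1}S']_{a_jb_j}\,dz ,
\]
and $\omega$ jumps by the analogous expression. By \eqref{local}, these two jumps differ by $O(\kappa^{-1}e^{-c|\zeta|^{k/p}})\,d\zeta$. On the inner boundary of the annulus, $\omega_n-\omega=O(\kappa^{-1})\,d\zeta$. Cauchy's theorem in the annulus now gives
\[
\oint_{|z|=\delta}\omega_n=\oint_{|\zeta|=\delta\kappa^p}\omega+O(\kappa^{-1}).
\]
The last integral differs from $2\pi\ii H_m$ by an exponentially small amount. This proves \eqref{mainZ}. \qed

\section{Proof of Theorem \ref{thm:genus}: the genus expansion}\label{sec:genus}

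We now apply steepest descent to RHP \ref{model} itself. Put $\zeta=\lambda^pz$, so that $\Theta(\zeta;t)=\Theta(z;s)/\hbar$. We allow $s$ to lie in a small complex neighbourhood of $s^\circ$. In this section $x,\Omega,M,S,R$ denote new objects, and $(\cdot)_\pm$ applied to a series in $1/w$ denotes its polynomial part and the remainder.

\subsection{The spectral curve}

For a polynomial $x=w^p+O(w^{p-2})$ put
\[
\xi:=\sum_m\frac mp\,s_mx^{m/p-1},\qquad y:=\xi_+,\qquad\Omega:=\theta(x^{1/p};s)_+ .
\]
We impose the $p-1$ equations
\begin{equation}\label{planar}
\xi_-=O(w^{-p}).
\end{equation}
They imply $\Omega'=(\xi x')_+=yx'$. At $s^\circ$ they are solved by $x^\circ$, with $y=y^\circ$.

Their Jacobian in $x$ is invertible at this point. Indeed, a variation $\delta x$ of degree at most $p-2$ gives $\delta\xi=y'\delta x/x'+O(w^{-p})$. If $(\delta\xi)_-=O(w^{-p})$, then $x'$ divides $y'\delta x$. But $(y^\circ)'$ does not vanish at the zeros $\phi=\ii\pi j/p$ of $(x^\circ)'$, so $\delta x=0$. Hence \eqref{planar} determines $x(w;s)$ holomorphically near $s^\circ$.

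The derivative of $\Omega$ in $s_1$ at fixed $x$ is the polynomial $\partial_{s_1}\Omega-y\,\partial_{s_1}x$. It equals $x^{1/p}+O(1/w)$, and therefore it equals $w$.

Label the roots $w_a(z)$ of $x(w)=z$ so that $w_a\sim u_a$ at infinity, and put $\varphi_j:=\Omega_{a_j}-\Omega_{b_j}$. At $s^\circ$, sheets $j$ and $j+1$ are glued along $(-1)^j[2,\infty)$. Up to constant non-zero factors,
\[
\varphi_{j,+}'\propto z^{2r}\sinh(q_0v)\quad\text{at }z=(-1)^j2\cosh pv,\qquad
\varphi_j'\propto z^{2r}\sin\frac{q_0\vartheta}p\quad\text{at }z=(-1)^j2\cos\vartheta .
\]
The first formula shows that the density $\frac\ii{2\pi}\varphi_{j,+}'$ has constant sign on the cut and vanishes like a square root at its end. It is positive by \eqref{sector}. Consequently $\varphi_j$ behaves like a $3/2$ power at the endpoint and is negative just outside the cut. Since $q_0<2p$, the second formula shows that $\varphi_j$ is monotone for $0<\vartheta<\pi/2$. Hence
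\begin{equation}\label{gap}
\varphi_j<0\quad\text{on }(-1)^j[0,2),\text{ including the origin.}
\end{equation}

\subsection{Steepest descent}

Open lenses around $\pm[2,\infty)$. The lips run close to the axis at first and join the boundaries of the lens sectors for large $|z|$. By \eqref{sector} and the positivity of the densities, $\re\varphi_j\ge c|z|^{k/p}$ on the lips outside small discs around $\pm2$. This inequality persists for $s$ near $s^\circ$. So does $\re\varphi_j\le-c$ on the part of the gap outside those discs and in a disc around $0$.

Inside the discs around $\pm2$, we move the contours of block $j$ so that they pass through the $j$-th critical value of $x(\cdot;s)$. This is allowed, because the jumps of $\Phi$ are constant and the blocks commute.

Define $M_{la}:=\pm\sqrt p\,w_a^{l-1}x'(w_a)^{-1/2}$, with cuts as in Section \ref{sec:global} and the overall sign chosen so that $M_{1a}\sim\gamma(u_a)$. Put
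\[
S:=C\,\Phi(\lambda^pz)\,Be^{-\Omega/\hbar}.
\]
Both $M\GG^{-1}$ and $\GG e^{(\Theta-\Omega)/\hbar}\GG^{-1}$ tend to lower unitriangular matrices at infinity. So we can choose a constant lower triangular $C$, with $C_{11}=\lambda^{(p-1)/2}$, such that $SM^{-1}\to I$.

The matrix $S$ has the cut jumps on the cuts. Its other jumps are $I+\sum_je^{-\varphi_j/\hbar}E_{b_ja_j}$ on the lips and $I+\sum_je^{\varphi_j/\hbar}E_{a_jb_j}$ on the gaps. Near $\pm2$ we use, in each block, the Airy parametrix of \cite{DKMVZ}. It matches $M$ up to a factor $I+O(\hbar)$ that has a full expansion in powers of $\hbar$. Near $0$ we use
\[
Me^{\Omega/\hbar}\,\Phi^0(z)\,e^{-\Omega/\hbar}.
\]
If a directed path leads from $a$ to $b$, then $\Omega_a-\Omega_b$ is a sum of functions $\varphi_j$. By \eqref{gap}, conjugation by $e^{\Omega/\hbar}$ therefore makes every element of $\mathfrak n$ exponentially small near $0$. So this parametrix matches $M$ up to $O(e^{-c/\hbar})$.

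The error matrix $R$ thus solves a small-norm problem. It has an expansion $R\sim I+\sum_{g\ge1}R_g\hbar^g$, and so does each coefficient of its series at $z=\infty$. All of this is uniform and holomorphic in $s$.

\subsection{Conclusion}

Outside the lenses and discs, $\psi=\lambda^{-(p-1)/2}e_1^TRMe^{\Omega/\hbar}$. Hence, as a series in $z^{-1/p}$,
\[
\hbar\,\partial_{s_1}\log\psi=w+O(\hbar),
\]
and every coefficient has a full expansion in $\hbar$. Now $D=\lambda\hbar\,\partial_{s_1}$, and the equation $Q\psi=\zeta\psi$ is a unitriangular linear system for the $\lambda^{-l}U_l$. At $\hbar=0$ it reduces to $x(w)=z$. This proves (a); derivatives in $s$ are controlled by Cauchy's estimate.

Near $0$ we have $C\Phi=RMe^{\Omega/\hbar}\Phi^0(z)$. So $C(\Res\Phi'\Phi^{-1})C^{-1}$ is obtained from $e^{\Omega(0)/\hbar}\mathcal Ne^{-\Omega(0)/\hbar}$ by conjugation with a bounded matrix with bounded inverse, and it is exponentially small. By \eqref{Rres} and another triangular system, so are the coefficients of $\mathcal R$. Then (b) follows from \eqref{closed} and Cauchy's estimate.

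By (b), the series solve $\mathcal R=0$ formally. At $\hbar=0$, the symbol of $\hbar\mathcal R$ is $(x\xi_-)_+$. Its top $p-1$ coefficients are a unitriangular transform of the equations \eqref{planar}. Their Jacobian is invertible, so each order in $\hbar$ is determined by the lower ones. This proves (c). \qed

\appendix
\section{The model Riemann--Hilbert problem}\label{app}

We prove Proposition \ref{prop:model}. The argument uses the Grassmannian picture of Segal and Wilson \cite{SW}, and two classical facts.

\begin{itemize}
\item[(F1)] \cite{CG}. Let $G$ be an invertible matrix function, holomorphic near a circle. Then $G=X_\infty^{-1}\zeta^{\mathsf K}X_0$, where $X_0$ and $X_\infty$ are holomorphic and invertible inside and outside the circle, and $\mathsf K$ is a diagonal integer matrix. Let $\Pi_+$ be the projection onto the Hardy space of the disc. The Toeplitz operator $f\mapsto\Pi_+(fG^{-1})$ on row vectors is Fredholm of index $\tr\mathsf K$. It is onto if $\mathsf K\ge0$, and invertible if and only if $\mathsf K=0$.
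\item[(F2)] \cite[Ch.~XI]{GGK}. If a holomorphic family of Fredholm operators on a disc is invertible at one point, its inverse is meromorphic, and the coefficients of the negative powers have finite rank.
\end{itemize}

\subsection{Reduction to a Toeplitz operator}

Let $t$ range over a bounded domain. The matrix $\hat\Phi\GG^{-1}$ jumps only on the four rays, and by \eqref{rayjump} these jumps are $I+O(e^{-c|\zeta|^{k/p}})$. Discard them in $|\zeta|<R_0$, with $R_0$ large. What remains is a small-norm problem. Its solution $X^\infty$ is holomorphic in $t$, has determinant one, and has a full expansion in $1/\zeta$. For $|\zeta|>R_0$ put
\[
\Phi^\infty:=X^\infty\GG e^\Theta B^{-1},\qquad G:=\Phi^\infty(\Phi^0)^{-1}.
\]
Then $G$ is holomorphic in $|\zeta|>R_0$. Its determinant is constant, since $\tr\Theta=0$.

Solutions of RHP \ref{model} are exactly the functions $\Phi=X_0\Phi^0=X_\infty\Phi^\infty$ with $X_0$ entire and $X_\infty(\infty)=I$. On a circle of any radius $R_1>R_0$ define
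\[
\mathcal T_Nf:=\Pi_+(\zeta^{-N}fG^{-1}).
\]
By (F1), $t\in\mathcal S$ if and only if $\mathcal T_0$ is invertible, and then $X_0=\mathcal T_0^{-1}I$ row by row.

This gives (a), except for reality. Let $\Sigma=\diag((-1)^a)$. For real $t$, the function $\overline{\Phi(\bar\zeta)}\Sigma$ has the same jumps as $\Phi$. Also $\overline{\GG(\bar\zeta)}\Sigma$ is a constant scalar multiple of $\GG$, and $\Sigma B(\bar\zeta)\Sigma=B(\zeta)$. Reality follows from uniqueness.

Let $\WW(t)$ be the space of row vectors $f\Phi^0$, with $f$ entire and $fG^{-1}$ meromorphic at infinity. Equivalently, $f\Phi^0Be^{-\Theta}$ is polynomially bounded. Each $\chi\in\WW$ has an expansion
\[
\chi Be^{-\Theta}\sim\big(\gamma(u_a)\,\hat\chi(u_a)\big)_{a=1}^p,\qquad\hat\chi\in\CC((u^{-1})),
\]
and $\chi\mapsto\hat\chi$ is injective. If $\chi$ depends holomorphically on $t$, with bounded degree, then $\partial_{t_m}\chi\in\WW$ and its series is $\partial_{t_m}\hat\chi+u^m\hat\chi$.

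Let $\WW_d$ be the subspace where $\deg\hat\chi<d$. Then $\WW_{pN}=(\ker\mathcal T_N)\Phi^0$. In particular $t\in\mathcal S$ if and only if $\WW_0=0$. Near any given $t$, the operator $\mathcal T_N$ is onto for large $N$, and then $\WW_{pN}$ is a holomorphic vector bundle of rank $pN$.

\subsection{The string equation}

Let $t\in\mathcal S$. Then $\WW$ consists of the combinations of the rows of $\Phi$ with polynomial coefficients, and $\hat\psi=1-H_1/u+\cdots$. The vectors $D^l\psi$, $l\ge0$, form a basis of $\WW$, and an element of $\WW$ is determined by the polynomial part of its series.

In particular $\zeta\psi=Q\psi$ for a unique monic operator $Q$ of order $p$. Comparing coefficients shows that $Q$ has no $D^{p-1}$ term and that $U_2=pDH_1$. The coefficients of $Q$ are real for real $t$, by (a).

On formal series $Q^{m/p}\psi=u^m\psi$, and the negative part of $Q^{m/p}$ contributes only $O(1/u)$. Moreover $\zeta\Phi'\Phi^{-1}$ is entire and polynomially bounded, so $\zeta\psi'\in\WW$. Therefore
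\[
\partial_{t_m}\psi=(Q^{m/p})_+\psi,\qquad\zeta\psi'=\Big(\tilde P-\frac{p-1}{2p}\Big)\psi .
\]
The compatibility of these equations with $Q\psi=\zeta\psi$ is \eqref{string}.

Write $\Phi'\Phi^{-1}=\mathsf A(\zeta)+\mathsf A_{-1}/\zeta$, with $\mathsf A$ a polynomial. The element $e_1^T\mathsf A\Phi$ of $\WW$ has the same polynomial part as $\psi'$, so it equals $P\psi$. Multiplying by $\zeta$ gives \eqref{Rres}. This proves (b).

\subsection{Behaviour at a pole}

Let $t=t(s)$, so that $D=\partial_s$. Take $d=pN$ with $N$ large, and a holomorphic basis $\chi_1,\dots,\chi_d$ of $\WW_d$ near $s=0$. Let $\mathsf M_{il}$ be the coefficient of $u^l$ in $\hat\chi_i$. Write $\mathsf M$ for the $d\times d$ matrix with $0\le l<d$. Then $t(s)\in\mathcal S$ if and only if $\det\mathsf M(s)\ne0$.

Suppose that $\det\mathsf M\equiv0$. Then $\WW_0$ has a holomorphic section $\chi\not\equiv0$, of some degree $-e<0$ for generic $s$. Each application of $D$ raises the degree by exactly one. So $D^l\chi$, $0\le l<d+e$, are independent elements of $\WW_d$, which is impossible. Thus the zero of $\det\mathsf M$ at $s=0$ is isolated. By (F2), $X_0$ is meromorphic in $s$. So is its inverse, since $\det X_0$ is constant. The identity $X_0=X_\infty G$ shows that the order of the pole is bounded in $\zeta$.

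Since $\WW_{d+p}/\WW_d$ has rank $p$, there is a holomorphic section $\chi_*$ of $\WW_{d+p}$ with $\hat\chi_*=u^d+\sum_{l<d}c_lu^l$. Then $D\chi_i-\mathsf M_{i,d-1}\chi_*$ lies in $\WW_d$, so it equals $\sum_{i'}\mathsf b_{ii'}\chi_{i'}$ with $\mathsf b$ holomorphic. Comparing the coefficients of $u^l$ for $0\le l<d$ gives
\[
\partial_s\mathsf M_{il}+\mathsf M_{i,l-1}=\mathsf M_{i,d-1}\,c_l+(\mathsf{bM})_{il}.
\]
Multiply by $(\mathsf M^{-1})_{li}$ and sum over $i$ and $l$. As $\psi=\sum_i(\mathsf M^{-1})_{0i}\chi_i$, the second term on the left contributes the coefficient of $u^{-1}$ in $\hat\psi$, which is $-H_1$. Hence
\[
H_1=\partial_s\log\det\mathsf M-c_{d-1}-\tr\mathsf b .
\]
So $H_1$ has a pole at $s=0$, and (c) is proved.

For (d), take $R_1$ so large that the circle surrounds $\mathsf I$. For $y\in\mathsf I$ and $s\ne0$ we have, row by row,
\[
\frac{I-X_0(y)^{-1}X_0(\zeta)}{\zeta-y}=\mathcal T_0^{-1}\,\Pi_+\Big(\frac{G(\zeta)^{-1}}{\zeta-y}\Big).
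\]
Indeed, the left side times $G^{-1}$ differs from $G^{-1}/(\zeta-y)$ by $X_0(y)^{-1}X_\infty(\zeta)/(\zeta-y)$, which is annihilated by $\Pi_+$.

By (F2), the polar part of $\mathcal T_0^{-1}$ has some finite order $L_1$, and its range lies in a fixed space of finite dimension $L_2$. Since $\Phi=X_0\Phi^0$, it follows that
\[
\mathbb K_{11}(x,y)=\mathbb K^{reg}(x,y;s)+s^{-L_1}\sum_{l=1}^{L_2}g_l(x)\,h_l(y;s),
\]
where $\mathbb K^{reg}$, $g_l$ and $h_l$ are bounded for $x,y\in\mathsf I$ and small $s$. Expand a determinant of this kernel by multilinearity in the columns. Every term with more than $L_2$ singular columns vanishes. So (d) holds with $L=L_1L_2$. \qed

\end{document}
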